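\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}{Invariant}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{proc}{Procedure}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\relint}{relint}

\title{Branch-and-Cut Complexity of Integer Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convex optimization with $n$ integer variables takes $2^n$ first-order queries, up to polynomial factors. We prove that branch-and-cut cannot come close to this bound. There are infeasible knapsack equations in $n+1$ nonnegative integer variables, of polynomial encoding size, for which every branch-and-cut proof has size $n^{\Omega(n)}$. The proof may branch on split disjunctions with unbounded coefficients, and it may add any cut that follows from the integrality of $0.99n$ linear forms, chosen anew at each step. The bound matches the $n^{O(n)}$ achieved by Lenstra-type branching. It also determines the worst-case length of Chv\'atal--Gomory proofs of infeasibility, up to the constant in the exponent. Earlier lower bounds were $2^{\Omega(n)}$ for instances with exponentially many constraints, and subexponential for instances of polynomial size.

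The result follows from a theorem on binary space partitions of convex bodies whose integer projections have small densities. This theorem gives the same lower bound for every convex body placed in a random lattice of comparable determinant.

\medskip
\noindent\textit{Keywords: integer optimization, branch-and-cut, cutting planes, stabbing planes, lower bounds}
\end{abstract}

\section{Branch-and-cut complexity}

Let $K\subseteq\R^n$ be a compact convex set. We study the effort needed to certify that
\begin{equation}\label{eq:problem}
K\cap\Z^n=\emptyset .
\end{equation}
A bound on the optimal value of a mixed-integer convex problem is a statement of this form, with $K$ the projection of a sublevel set onto the integer variables.

The amount of \emph{information} needed for this task is well understood. The lower bounds of Basu, Jiang, Kerger and Molinaro~\cite{BJKM} and the centerpoint method~\cite{BO} place the first-order information complexity of mixed-integer convex optimization at $2^n$, up to factors polynomial in the dimension and in the logarithms of the other parameters. Solvers, however, establish~\eqref{eq:problem} by branching and by adding cutting planes. We ask whether these two operations, used in the best possible way, can match the information bound. To make the answer as strong as possible, we define them generously.

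\begin{definition}
A set $Q\subseteq\R^n$ is \emph{$\ell$-free} if there is a matrix $V\in\Z^{\ell\times n}$ such that $Vx\notin\Z^\ell$ for all $x\in Q$.
\end{definition}

\begin{definition}\label{def:proof}
A \emph{branch-and-cut proof of rank $\ell$} for $K$ is a finite rooted tree whose nodes are labelled by convex sets. The root has label $K$ and the leaves have empty labels. An inner node with label $D$ has children with labels $D\cap H_1,\dots,D\cap H_s$, where $s\ge1$, the $H_i$ are closed halfspaces, and $D\setminus(H_1\cup\dots\cup H_s)$ is $\ell$-free. The \emph{size} of the proof is its number of nodes.
\end{definition}

A node with one child adds a cutting plane, which remains available to all its descendants. Rank one already contains branching on any split disjunction $\langle\xi,x\rangle\le b$ or $\langle\xi,x\rangle\ge b+1$, with $\xi\in\Z^n$ and $b\in\Z$. This is known as general branch-and-bound, or Stabbing Planes~\cite{SP}. Rank one also contains all Chv\'atal--Gomory cuts and all split cuts. In particular, a cutting-plane proof with unrestricted reuse of earlier cuts is a proof whose tree is a path. Rank $\ell$ contains the $\ell$-branch split cuts and the intersection cuts from lattice-free sets in $\ell$ integer variables. In rank $n$ every true statement~\eqref{eq:problem} has a one-step proof. See~\cite{Basu,BCDJ} for the general theory of such proofs.

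By the flatness theorem, every $K$ satisfying~\eqref{eq:problem} has a proof of size $n^{O(n)}$ that uses only split branching: one enumerates the $n^{O(1)}$ lattice hyperplanes that meet $K$ in a flat direction, and recurses~\cite{Lenstra,Kannan}. Cook, Coullard and Tur\'an~\cite{CCT} obtained Chv\'atal--Gomory proofs of length $n^{O(n)}$ for rational polytopes, together with a lower bound of $2^{\Omega(n)}$. Dadush and Tiwari~\cite{DT} and Dey, Dubey and Molinaro~\cite{DDM} proved $2^{\Omega(n)}$ for general branch-and-bound. These lower bounds use exponentially many constraints. For instances of polynomial size, subexponential bounds are known for cutting planes~\cite{Pudlak}, for branching with bounded coefficients~\cite{FGI}, and for general branch-and-bound~\cite{GP}. They rest on monotone circuit complexity. All of these results concern $0/1$ problems, where branching on variables gives proofs of size $O(2^n)$. To our knowledge, no lower bound beyond $2^{O(n)}$ was known, even for pure Chv\'atal--Gomory proofs of infeasibility.

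\subsection{Our contributions}

\paragraph{A tight lower bound.} We close the gap between $2^{\Omega(n)}$ and $n^{O(n)}$, using a single linear equation. Table~\ref{tab} compares the bounds.

\begin{theorem}\label{thm:knapsack}
Fix $\eps\in(0,1)$. For all sufficiently large $n$ there are positive integers $a_1,\dots,a_{n+1},b$, each with $n^{O(1)}$ bits, such that the polytope
\[
\{y\in\R^{n+1}:\ a_1y_1+\dots+a_{n+1}y_{n+1}=b,\ y\ge0\}
\]
contains no integer point, and every branch-and-cut proof of this fact of rank at most $(1-\eps)n$ has size at least $n^{\eps^2n/450}$.
\end{theorem}

Taking $\eps=0.95$ and using the upper bounds above gives the following.

\begin{corollary}\label{cor:tight}
For rational polytopes in $\R^n$ without integer points, the worst-case size of a smallest proof is $n^{\Theta(n)}$ in each of these systems: Chv\'atal--Gomory cuts, split cuts, general branch-and-bound, and branch-and-cut with split disjunctions and split cuts.
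\end{corollary}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Measure & Earlier lower bound & This paper & Upper bound\\
\midrule
Oracle queries & $\Omega(2^n)$ \cite{BJKM} & & $2^n$ \cite{BO}\\
Running time & & & $(\log n)^{O(n)}$ \cite{RR}\\
Chv\'atal--Gomory proofs & $2^{\Omega(n)}$ \cite{CCT} & $n^{\Omega(n)}$ & $n^{O(n)}$ \cite{CCT}\\
General branch-and-bound & $2^{\Omega(n)}$ \cite{DT,DDM} & $n^{\Omega(n)}$ & $n^{O(n)}$ \cite{Lenstra,Kannan}\\
Both, on polynomial-size input & $2^{n^{\Omega(1)}}$ \cite{Pudlak,GP} & $n^{\Omega(n)}$ & $n^{O(n)}$\\
\bottomrule
\end{tabular}
\caption{Dependence on the number $n$ of integer variables. The first two rows omit polynomial factors.}\label{tab}
\end{table}

\paragraph{Typical instances.} Hardness depends on the position of the lattice, and the shape of the body is immaterial. A convex body is \emph{isotropic} if it has volume one, centroid zero, and a covariance matrix that is a multiple of the identity. Every convex body has an isotropic affine image.

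\begin{theorem}\label{thm:random}
Fix $\eps\in(0,1)$, let $n$ be sufficiently large, and let $K_0\subseteq\R^n$ be any isotropic convex body. Let $T\Z^n$ be a Haar-random lattice of determinant one, let $w$ be independent and uniform in $[0,1]^n$, and put $K=\frac12T^{-1}K_0+w$. With probability at least $1-3\cdot2^{-n}$, the body $K$ contains no integer point, and every branch-and-cut proof for $K$ of rank at most $(1-\eps)n$ has size at least $n^{\eps^2n/450}$.
\end{theorem}

The choice of the basis $T$ does not matter, since unimodular maps take proofs to proofs. When $K_0$ is a ball or a cube, these are random closest vector problems.

\paragraph{A general criterion.} Both theorems come from one geometric condition.

\begin{definition}\label{def:spread}
Let $K\subseteq\R^n$ be a convex body and let $X$ be uniform in $K$. We call $K$ \emph{$\lambda$-spread up to rank $m$} if, for every $k\le m$ and every $V\in\Z^{k\times n}$ with $V\Z^n=\Z^k$, the density of $VX$ is at most $\lambda^{-k}$.
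\end{definition}

A \emph{binary space partition} of $K$ is a finite binary tree in which the two edges below each inner node are labelled by a halfspace and its complement. The \emph{cell} of a leaf is the intersection of $K$ with the labels on the path to that leaf. Logarithms are to base $2$.

\begin{theorem}\label{thm:main}
There is a constant $C_0$ with the following property. Let $1\le\ell<m<n$ and $\lambda\ge C_0\log^{21}(2n)$, and let $K\subseteq\R^n$ be $\lambda$-spread up to rank $m$. Then every binary space partition of $K$ into $\ell$-free cells has more than $\lambda^{(m-\ell)/56}$ cells. The same bound holds for the size of every branch-and-cut proof of rank $\ell$ for $K$.
\end{theorem}

A weaker bound follows from one-dimensional information alone.

\begin{corollary}\label{cor:variance}
Let $X$ be uniform in a convex body $K\subseteq\R^n$, and suppose that $\operatorname{Var}\langle\xi,X\rangle\ge\sigma^2$ for all nonzero $\xi\in\Z^n$. Then every proof of rank one for $K$ has size $2^{\Omega(\min\{n,\ \sigma^2/\log^{42}(2n)\})}$.
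\end{corollary}

\subsection{Discussion and future avenues}

Theorem~\ref{thm:knapsack} bounds the size of proofs, so it applies however much time is spent on choosing disjunctions and cuts. It is unaffected by lattice reformulations. It shows that the running time $(\log n)^{O(n)}$ of Reis and Rothvoss~\cite{RR} is out of reach for branch-and-cut. To improve substantially on Lenstra-type branching, a proof in the sense of Definition~\ref{def:proof} must use the integrality of almost $n$ linear forms in a single step.

Lower bounds of order $n^{\Omega(n)}$ are known for lattice enumeration along a fixed reduced basis~\cite{HS}. It is also known that random lattices have no dense sublattices~\cite{Thunder,SW}, and that this limits basis reduction~\cite{GHKN}. Our instances use the same property. The difficulty is to handle directions that are chosen adaptively, may be arbitrarily long, and may be used in long chains of cuts.

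Several ideas in our argument have counterparts in Boolean complexity. Restoring spread by passing to a heavy section is analogous to the density-restoring step of~\cite{GLMWZ}. Removing a small error set for each line of a proof follows the lifting theorem of~\cite{GGKS}. Weighing moves by subtree sizes is the accounting of asymmetric Prover--Delayer games~\cite{BGL}. The main geometric input is the subspace flatness theorem of~\cite{RR}. Its recent improvement~\cite{LRR} would only lower the powers of $\log n$ above.

We have not optimized constants, and the correct multiple of $n\log n$ in the exponent is open. Our hard instances are random, and an explicit family would be valuable. Finally, the unit cube is not spread, so our criterion says nothing about $0/1$ problems. We expect that they behave similarly.

\begin{conj}
There are infeasible knapsack equations in $n$ binary variables, of polynomial encoding size, for which every branch-and-cut proof of rank one has size $2^{\Omega(n)}$.
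\end{conj}

Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:instances} derives the other results.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

An adversary walks down the partition tree. It holds a spread convex set $B$ inside an affine lattice subspace, and it tries to lose volume no faster than a fixed power of the number of remaining leaves. When $B$ ceases to be spread, the adversary fixes some integer linear forms at integer values.

The obstacle is that a single cut can remove a large volume lying between lattice hyperplanes. The adversary therefore does not intersect $B$ with such a cut. It removes a much smaller set, after which the violated side of the cut contains no large spread set. At a leaf, $B$ may extend outside the cell, but its central part cannot. That central part is too wide to be $\ell$-free.

\subsection{Bodies, sections and cores}

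Fix $n,m,\ell,\lambda,K$ as in the theorem. Halfspaces may be open or closed, and we count $\emptyset$ and $\R^n$ among them.

A \emph{flat} is a translate of a rational linear subspace of $\R^n$ of codimension at most $m$. It is a \emph{lattice flat} if it contains an integer point. In this section, a \emph{body} is a nonempty, bounded, relatively open convex set $B$ whose affine hull is a flat. It is a \emph{lattice body} if that flat is a lattice flat. Let $\Lambda_B$ be the lattice of integer vectors parallel to $\aff B$. We write $|\cdot|$ for volume in $\aff B$, normalized so that $\Lambda_B$ has covolume one, and $c(B)$ for the centroid. By Gr\"unbaum's theorem~\cite{Grunbaum}, a halfspace that contains $c(B)$ contains at least a quarter of the volume of $B$.

For $0\le k\le m-\codim B$, a \emph{$k$-projection} of $B$ is an affine map $\pi:\aff B\to\R^k$ whose linear part maps $\Lambda_B$ onto $\Z^k$. For a lattice body we also require that integer points go to integer points. The \emph{sections} $B_u=B\cap\pi^{-1}(u)$, for $u\in\pi(B)$, are bodies, and $|B|=\int|B_u|\,du$. If $B$ is a lattice body and $u\in\Z^k$, then $B_u$ is a lattice body. Put
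\[
M_\pi(B)=\sup_u|B_u|.
\]
We call $B$ \emph{$\mu$-spread} if $M_\pi(B)\le\mu^{-k}|B|$ for all $k$ and all $k$-projections $\pi$. The hypothesis of the theorem says that the interior of $K$ is $\lambda$-spread.

We will use the following factorization twice. Let $B$ be a lattice body, let $j\le m-\codim B$, and let $V:\aff B\to\R^j$ be affine and integral on integer points. Choosing a basis of the image lattice gives
\begin{equation}\label{eq:factor}
V=\iota\circ\pi,
\end{equation}
where $\pi$ is an $i$-projection of $B$ with $i\le j$, and $\iota$ is an injective affine map with $\iota(\Z^i)\subseteq\Z^j$.

For $0<v\le|B|$, define the \emph{core}
\[
Z(B,v)=\{c(Q):\ Q\subseteq B\text{ is a body},\ \aff Q=\aff B,\ |Q|\ge v\},
\]
and write $Z_t(B)=Z(B,2^{-t}|B|)$ for $t\ge0$. Cores grow when $v$ decreases or when $B$ is enlarged within its affine hull. They are the zonoid regions of~\cite{KM}, also called Ulam floating bodies~\cite{HSW}. We prove the properties that we need.

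\begin{lemma}\label{lem:core}
Let $B$ be a body and $0<v\le|B|$.
\begin{enumerate}
\item[(a)] $Z(B,v)$ is the set of means of probability densities on $B$ that are bounded by $1/v$. It is compact and convex.
\item[(b)] Every convex subset of $\aff B$ that misses $Z(B,v)$ lies in a closed halfspace $G$ with $|B\cap G|\le v$.
\item[(c)] Let $B_0,B_1$ be bodies whose affine hulls are translates of $\aff B$, and let $0<\delta<1$. If $(1-\delta)B_0+\delta B_1\subseteq B$, then
\[
(1-\delta)Z(B_0,v_0)+\delta Z(B_1,v_1)\subseteq Z(B,v_0^{1-\delta}v_1^{\delta}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Z'(v)$ be the set of means in the statement. It is compact and convex, and it contains $Z(B,v)$. For a linear function $\theta$ that is not constant on $B$, define $q(v)$ by $|B\cap\{\theta>q(v)\}|=v$, with $q(|B|)=\inf_B\theta$. The uniform density on this cap is the only density bounded by $1/v$ that maximizes the mean of $\theta$. Thus every boundary point of $Z'(v)$ in $\aff B$ is the centroid of a cap of volume $v$, and
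\begin{equation}\label{eq:support}
\max_{Z'(v)}\theta=\int_0^1q(sv)\,ds\ \ge\ q(v).
\end{equation}
Given $z\in Z'(v)$, take the largest $v'$ with $z\in Z'(v')$. If $v'=|B|$, then $z=c(B)$. Otherwise $z$ is a boundary point of $Z'(v')$. Indeed, an interior point is a proper convex combination of $c(B)$ and a point of $Z'(v')$, and the corresponding mixture has density bounded by a constant less than $1/v'$. In both cases $z\in Z(B,v)$.

(b) Separate the set from $Z(B,v)$ within $\aff B$ and use~\eqref{eq:support}.

(c) Put $v=v_0^{1-\delta}v_1^\delta$. Fix $\theta$ and let $q_0,q_1,q$ be the functions above for $B_0,B_1,B$. The Brunn--Minkowski inequality, applied to the caps of volumes $sv_0$ and $sv_1$, gives $q(sv)\ge(1-\delta)q_0(sv_0)+\delta q_1(sv_1)$. Integrate over $s$ and compare support functions.
\end{proof}

\begin{lemma}\label{lem:marginal}
Let $\pi$ be a $k$-projection of a body $Q$, with $k\ge1$, and let $M=M_\pi(Q)$.
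\begin{enumerate}
\item[(a)] The centroid $z=c(Q)$ lies in $Z(Q_{\pi z},4^{-k}M)$.
\item[(b)] $\vol\pi(Z_{6k}(Q))\ge4^{-k}|Q|/M$.
\item[(c)] $|Q_{\pi z}|\ge4^{-t-k}M$ for every $z\in Z_t(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\psi(u)=\log(M/|Q_u|)$ is convex on $\pi(Q)$ and has infimum zero. For every $u_0\in\pi(Q)$,
\[
\int2^{-\psi}\ \ge\ 2^{-k}\int_{\pi(Q)}2^{-\psi((u+u_0)/2)}\,du\ \ge\ 2^{-k-\psi(u_0)/2}\int2^{-\psi/2}.
\]
Let $U$ be the projection of a uniform point of $Q$. Its density is proportional to $2^{-\psi}$, so letting $\psi(u_0)\to0$ gives
\begin{equation}\label{eq:moment}
\E\,2^{\psi(U)/2}\le2^k .
\end{equation}

(a) By Lemma~\ref{lem:core}(c), the function $g(x)=\log\max\{v:x\in Z(Q_{\pi x},v)\}$ is concave on $Q$. We have $z=\E\,c(Q_U)$ and $g(c(Q_u))=\log|Q_u|$. Jensen's inequality and~\eqref{eq:moment} give $g(z)\ge\log M-\E\psi(U)\ge\log M-2k$.

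(b) The set $L=\{\psi<2k+2\}$ is convex. By~\eqref{eq:moment} it contains $U$ with probability at least $1/2$, so $\vol L\ge|Q|/(2M)$. For $w\in L$, choose $u$ uniformly in $(w+L)/2\subseteq L$, and then a uniform point of $Q_u$. This point has density at most
\[
\frac{2^k}{\vol L}\cdot\frac{2^{2k+2}}{M}\le\frac{2^{6k}}{|Q|}.
\]
Its mean lies in $Z_{6k}(Q)$ and projects to the midpoint of $w$ and the centroid of $L$. Hence $\pi(Z_{6k}(Q))$ contains a translate of $L/2$, whose volume is at least $4^{-k}|Q|/M$.

(c) Write $z=\E X$, where $X$ has density at most $2^t/|Q|$. Then $2^{\psi(\pi z)/2}\le\E\,2^{\psi(\pi X)/2}\le2^{t+k}$.
\end{proof}

\subsection{Restoring spread}

Reis and Rothvoss proved that the covering radius of a convex body in $\R^k$ is within a factor $O(\log^3(2k))$ of the best volume bound over all lattice projections. We use this in the following form.

\begin{theorem}[\cite{RR}]\label{thm:RR}
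There is a constant $C\ge1$ such that the following holds with $r=C\log^3(2n)$. Let $k\le n$ and let $Y\subseteq\R^k$ be compact and convex. Suppose that $\vol\omega(Y)\ge r^j$ for all $1\le j\le k$ and all linear maps $\omega$ with $\omega(\Z^k)=\Z^j$. Then every translate of $\frac1{14}Y$ contains an integer point.
\end{theorem}

We now fix the parameters
\[
\rho=\lambda^{1/7},\qquad R=\rho^3,\qquad S=m\log\rho,
\]
and choose $C_0$ so that $\rho\ge2^{10}r$. The \emph{cost} of a body $B\subseteq K$ is
\[
\cost(B)=\log\frac{|K|}{|B|}-\codim(B)\log(32R).
\]
Since $K$ is $\lambda$-spread, $|B|\le\lambda^{-\codim B}|K|$. As $\lambda\ge32R^2$, it follows that
\begin{equation}\label{eq:codim}
\codim B\le\frac{\cost(B)}{\log R}.
\end{equation}

Call a body $B$ \emph{$t$-thick} if $\vol\pi(Z_{t+6k}(B))\ge r^k$ for all $k\ge1$ and all $k$-projections $\pi$. Theorem~\ref{thm:RR} applies to these projected cores, because $\omega\circ\pi$ is a $j$-projection and $Z_{t+6j}(B)\subseteq Z_{t+6k}(B)$. Together with Lemma~\ref{lem:marginal}(b), this gives two facts for every $k$-projection $\pi$ with $k\ge1$:
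\begin{align}
B\text{ is $\mu$-spread}&\ \Longrightarrow\ \vol\pi(Z_{6k}(B))\ge(\mu/4)^k,\label{eq:spreadthick}\\
B\text{ is $t$-thick}&\ \Longrightarrow\ \text{every translate of }\tfrac1{14}\pi(Z_{t+6k}(B))\text{ meets }\Z^k.\label{eq:round}
\end{align}
In particular, $4r$-spread bodies are $0$-thick. The next lemma is a partial converse.

\begin{lemma}\label{lem:restore}
Let $B\subseteq K$ be a $t$-thick lattice body and let $\pi$ be a projection of $B$, possibly of rank zero. Then $B$ contains an $R$-spread lattice body $B'$ on which $\pi$ is constant and
\[
\cost(B')\le\cost(B)+t+\log\frac{|B|}{M_\pi(B)}.
\]
The last term vanishes when $\pi$ has rank zero.
\end{lemma}

\begin{proof}
We use induction on $\dim B$. If $\pi$ has rank zero and $B$ is $R$-spread, take $B'=B$. This covers the case $\codim B=m$.

Otherwise, let $\Omega$ be the supremum of $R^k|B_0|$ over all sections $B_0$ of $B$ on which $\pi$ is constant, where $k=\dim B-\dim B_0$. Integer lattices have covolume at least one, so $\Omega$ is finite. Also $\Omega\ge M_\pi(B)$. Choose such a section with $k\ge1$ and $R^k|B_0|\ge\Omega/2$. Let $\pi'$ be a $k$-projection having $B_0$ as its section over some $u_0\in\R^k$, and put $M=M_{\pi'}(B)$. By the choice of $B_0$,
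\[
B_0\text{ is $(R/2)$-spread},\qquad |B_0|\ge M/2,\qquad M\ge\tfrac12R^{-k}M_\pi(B).
\]

The point $u_0$ need not be integral. By~\eqref{eq:round}, with $\delta=1/14$, there is $z\in Z_{t+6k}(B)$ such that $u=(1-\delta)u_0+\delta\pi'z$ lies in $\Z^k$. Let $B_1$ and $\widetilde B$ be the sections of $B$ over $\pi'z$ and $u$. Then $\widetilde B$ is a lattice body, $\pi$ is constant on it, and it contains $(1-\delta)B_0+\delta B_1$. Lemma~\ref{lem:marginal}(c) gives $|B_1|\ge2^{-2t-14k}M$. With $t'=t/2+2k$ we obtain
\[
M\ \ge\ |\widetilde B|\ \ge\ |B_0|^{1-\delta}|B_1|^\delta\ \ge\ 2^{-1-t/7-k}M\ \ge\ 2^{-t'}M .
\]
By Lemma~\ref{lem:core}(c), for every $j\ge1$,
\[
Z_{t'+6j}(\widetilde B)\supseteq(1-\delta)Z_{6j}(B_0)+\delta\,c(B_1).
\]
The affine hulls of $B_0$ and $\widetilde B$ are parallel. So by~\eqref{eq:spreadthick} every $j$-projection of the right side has volume at least $(R/16)^j\ge r^j$. Thus $\widetilde B$ is $t'$-thick.

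Apply the induction hypothesis to $\widetilde B$ with the projection of rank zero. The resulting body $B'$ satisfies
\begin{align*}
\cost(B')&\le\cost(\widetilde B)+t'\\
&\le\cost(B)+\log\frac{|B|}{M_\pi(B)}+2t'+1+k\log R-k\log(32R).
\end{align*}
Finally, $2t'+1-5k=t+1-k\le t$.
\end{proof}

\subsection{Entering or discarding a halfspace}

An \emph{anchor} is an $R$-spread lattice body in $K$ of cost at most $S$. The following dichotomy is the main step of the proof. In its second case the halfspace $H$ may contain much of $B$, yet only a small part of $B$ is removed.

\begin{lemma}\label{lem:dichotomy}
Let $B\subseteq K$ be an $R$-spread lattice body, let $H$ be a halfspace, and let $0<t\le S$. At least one of the following holds.
\begin{enumerate}
\item[(i)] $B\cap H$ contains an $R$-spread lattice body of cost at most $\cost(B)+t+2$.
\item[(ii)] There is a body $B^-\subseteq B$ with $\aff B^-=\aff B$ and $|B^-|\ge(1-2^{-t/2})|B|$ such that $B^-\cap H$ contains no anchor.
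\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (i) fails, and let $P=Z_t(B)\cap H$. If $P$ is empty, then Lemma~\ref{lem:core}(b) lets us remove all of $B\cap H$ while losing volume at most $2^{-t}|B|$, and (ii) holds. So assume $P\ne\emptyset$.

Put $v_k=2^{-t}\rho^{-k}|B|$. We construct a tree of lattice flats with root $\aff B$. Each node $A$, of codimension $k$ in $\aff B$, will satisfy
\begin{equation}\label{eq:node}
\emptyset\ne P\cap A\subseteq Z(B\cap A,v_k).
\end{equation}
This holds at the root. Steps 1--3 describe how to expand a node $A$.

\medskip\noindent\emph{Step 1: a thin projection exists.}
Let $E=\relint(B\cap A\cap H)$. By~\eqref{eq:node}, each $z\in P\cap A$ is the centroid of a body $Q\subseteq B\cap A$ with $\aff Q=A$ and $|Q|\ge v_k$. Since $z\in H$, the body $Q^+=\relint(Q\cap H)\subseteq E$ has $|Q^+|\ge|Q|/4$. In particular $\aff E=A$ and $|E|\ge v_k/4$. Define
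\[
Y_j=Z(E,2^{-6j}v_k/4),
\]
and call a $j$-projection $\pi$ of $E$ \emph{thin} if $j\ge1$ and $\vol\pi(Y_j)<r^j$.

If there is no thin projection, then $E$ is $t'$-thick for $t'=\log(4|E|/v_k)$. Lemma~\ref{lem:restore} then gives an $R$-spread lattice body in $E$ of cost at most
\[
\cost(E)+t'=\cost(B)+t+2+k\log\rho-k\log(32R),
\]
so (i) holds. Hence there is a thin projection. Let $\pi$ be one of smallest rank $j$.

\medskip\noindent\emph{Step 2: points of $P$ remain in the cores of the sections.}
Let $z,Q,Q^+$ be as in Step 1. Since $Z_{6j}(Q^+)\subseteq Y_j$, Lemma~\ref{lem:marginal}(b) and thinness give
\[
M_\pi(Q)\ge M_\pi(Q^+)\ge(4r)^{-j}v_k/4 .
\]
As $\rho\ge64r$, Lemma~\ref{lem:marginal}(a) shows that
\begin{equation}\label{eq:child}
z\in Z\big((B\cap A)_{\pi z},\,v_{k+j}\big).
\end{equation}
In particular this section of $B$ has volume at least $v_{k+j}$. It has volume at most $R^{-k-j}|B|$, because $B$ is $R$-spread. Since $R=\rho^3$, we conclude that
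\begin{equation}\label{eq:rank}
\rho^{k+j}\le2^{t/2},\qquad\text{and hence}\qquad k+j\le m/2 .
\end{equation}

\medskip\noindent\emph{Step 3: few lattice sections meet $P$.}
We first show that $z$ is close to $Y_j$. Let $\theta$ be a linear function that is not constant on $A$, and let $\sigma$ be its standard deviation on $Q$. Since $|Q^+|\ge|Q|/4$, we have $|\theta(z-c(Q^+))|\le4\sigma$. A log-concave density on $\R$ with standard deviation $\sigma$ is bounded by $1/\sigma$~\cite{LV}. So the density of $\theta$ on $Q^+$ is at most $4/\sigma$, and the means of its upper and lower halves differ by at least $\sigma/8$. The centroids of both halves lie in $Y_j$, as does $c(Q^+)$. Since $\theta$ was arbitrary, $z\in Y_j+32(Y_j-Y_j)$. With $Y=\pi(Y_j)$, $W=Y-Y$ and any $y\in Y$, this gives
\[
\pi(P\cap A)\subseteq y+33W .
\]

Choose $\eta\ge1$ with $\vol(\eta Y)=r^j$. By the minimality of $j$, the set $\eta Y$ satisfies the hypothesis of Theorem~\ref{thm:RR}, so it contains a fundamental domain of $\Z^j$. The number of integer points in $y+66W$ is therefore at most
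\[
\vol(66W+\eta Y)\le\vol(67\eta W)\le(268r)^j ,
\]
where the last step uses the Rogers--Shephard bound $\vol(Y-Y)\le4^j\vol Y$~\cite{RS}. A $\frac12$-net of the polar of $W$ defines a polytope $W'$ with at most $5^j$ facets and $W\subseteq W'\subseteq2W$.

The \emph{children} of $A$ are the flats $\pi^{-1}(u)$ with $u\in\Z^j\cap\pi(P\cap A)$. They satisfy~\eqref{eq:node} by~\eqref{eq:child}. The \emph{discarded sets} of $A$ are the sets $H\cap\pi^{-1}(F)$, where $F$ is either
\begin{itemize}
\item a single integer point of $y+33W'$ outside $\pi(P\cap A)$, or
\item the open halfspace beyond a facet of $y+33W'$.
\end{itemize}
Every discarded set is convex and misses $Z_t(B)$. Every $x\in A\cap H$ with $\pi x\in\Z^j$ lies in a child or in a discarded set. The number of children and discarded sets together is at most $(268r)^j+5^j\le\rho^j$.

\medskip\noindent\emph{Step 4: trimming.}
The tree is finite, since codimensions increase along it. Give the root weight $1$, and give each child and each discarded set of $A$ weight $\rho^{-k-j}$. These weights sum to at most $\rho^{-k}$, the weight of $A$. So the discarded sets of the whole tree have total weight at most $1$. By~\eqref{eq:rank} there are at most $2^{t/2}$ of them.

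By Lemma~\ref{lem:core}(b), each discarded set lies in a closed halfspace that meets $B$ in volume at most $2^{-t}|B|$. Remove all these halfspaces from $B$. What remains is a body $B^-$ with $|B^-|\ge(1-2^{-t/2})|B|$.

\medskip\noindent\emph{Step 5: no anchor remains in $H$.}
Call a node $A$, of codimension $k$ in $\aff B$, \emph{occupied} if $B^-\cap H\cap A$ contains an $R$-spread lattice body $O$ with $\cost(O)\le S+k\log(2\rho)$. We show that every occupied node has an occupied child. Since the tree is finite, the root is then not occupied, which is (ii).

Let $\pi$ and $j$ be as chosen at $A$. By~\eqref{eq:codim} we have $\codim O\le m/3+k$, so $\codim O+j\le m$ by~\eqref{eq:rank}. Factor $\pi=\iota\circ\pi'$ on $\aff O$ as in~\eqref{eq:factor}, with $\pi'$ an $i$-projection of $O$. The set $O$ lies in $H$ and misses all discarded sets. So $\iota$ sends each integer point of $U=\pi'(O)$ to the value of $\pi$ on a child of $A$. In particular $U$ contains at most $\rho^j$ integer points. If $i=0$, then $O$ lies in a child and we are done.

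Let $i\ge1$. By averaging, some translate $\frac12U+a$ contains at least $2^{-i}\vol U$ integer points. Since $O$ is $0$-thick, \eqref{eq:round} provides an integer vector $p$ with $a+p\in\frac12U$. Then $\frac12U+a+p\subseteq U$, so $\vol U\le(2\rho)^j$. Hence $M_{\pi'}(O)\ge(2\rho)^{-j}|O|$.

Lemma~\ref{lem:restore} now gives an $R$-spread lattice body $O'\subseteq O$ on which $\pi'$ is constant, with $\cost(O')\le S+(k+j)\log(2\rho)$. This constant is integral because $O'$ is a lattice body. Thus $O'$ lies in a child of $A$, and that child is occupied.
\end{proof}

\subsection{The adversary}

Consider a binary space partition of $K$ with $N\le\lambda^{(m-\ell)/56}=\rho^{(m-\ell)/8}$ leaves. We find a cell that is not $\ell$-free. Let $N_\nu$ be the number of leaves below a node $\nu$.

\begin{proc}
Start at the root, with $B$ the interior of $K$. At an inner node $\nu$, name the children $\nu_1,\nu_2$ so that $N_{\nu_1}\le N_{\nu_2}$, and let $H$ be the label of the edge to $\nu_1$. Apply Lemma~\ref{lem:dichotomy} with $t=2\log(N_\nu/N_{\nu_1})$.
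\begin{enumerate}
\item In case (i), move to $\nu_1$ and replace $B$ by the body found there.
\item In case (ii), move to $\nu_2$ and replace $B$ by the $R$-spread lattice body that Lemma~\ref{lem:restore} finds in $B^-$, using the projection of rank zero.
\end{enumerate}
\end{proc}

\begin{invariant}\label{inv}
At node $\nu$, the set $B$ is an $R$-spread lattice body with $\cost(B)\le4\log(N/N_\nu)$. For every label $G$ on the path to $\nu$, the set $B\setminus G$ contains no anchor.
\end{invariant}

The invariant holds at the root. Lemma~\ref{lem:dichotomy} applies because $2\le t\le2\log N\le S$. In case (i) the cost grows by at most $t+2\le4\log(N_\nu/N_{\nu_1})$, and the new body lies in the new label. In case (ii) we have $|B^-|\ge(N_{\nu_2}/N_\nu)|B|\ge|B|/2$. So $B^-$ is $(R/2)$-spread, hence $0$-thick, and the cost grows by at most $\log(N_\nu/N_{\nu_2})$. The condition on the new label is the conclusion of (ii). The conditions on older labels persist because $B$ only shrinks.

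Let $B$ be the body held at the final leaf. By Invariant~\ref{inv} and~\eqref{eq:codim},
\begin{equation}\label{eq:final}
\cost(B)\le\tfrac12(m-\ell)\log\rho\le S/2,\qquad\codim B\le m-\ell .
\end{equation}

\begin{lemma}\label{lem:leaf}
The cell of the final leaf contains $\frac12\big(c(B)+Z_{6m}(B)\big)$.
\end{lemma}

\begin{proof}
Let $x=\frac12(c(B)+c(Q))$, where $Q\subseteq B$ has the same affine hull and $|Q|\ge2^{-6m}|B|$. Then $x\in K$. Suppose that $x$ lies in the complement $H$ of a label on the path. Write $H$ as $\{\theta>\beta\}$ or $\{\theta\ge\beta\}$ with $\theta$ linear. We find an anchor in $B\cap H$, contrary to Invariant~\ref{inv}.

If $\theta$ is constant on $B$, then $B$ itself is such an anchor. Otherwise let $B^+$ and $Q^+$ be the parts of $B$ and $Q$ on which $\theta$ exceeds its value at the respective centroid. Then $E=\frac12(B^++Q^+)$ is a lattice body in $B\cap H$, and $B^+$ is $(R/4)$-spread. Put $v=2^{-3m-2}|B|$, so that $v\le\sqrt{|B^+||Q^+|}\le|E|$. By Lemma~\ref{lem:core}(c),
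\[
Z(E,2^{-6j}v)\supseteq\tfrac12\big(Z_{6j}(B^+)+c(Q^+)\big).
\]
By~\eqref{eq:spreadthick}, every $j$-projection of the right side has volume at least $(R/32)^j\ge r^j$. So $E$ is $t'$-thick for $t'=\log(|E|/v)$. Lemma~\ref{lem:restore} gives an $R$-spread lattice body in $E$ of cost at most
\[
\cost(E)+t'=\cost(B)+3m+2\le S,
\]
where we used~\eqref{eq:final} and $S\ge10m$. This body is an anchor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V\in\Z^{\ell\times n}$. By~\eqref{eq:final} we may factor $V=\iota\circ\pi$ on $\aff B$, with $\pi$ an $i$-projection of $B$. If $i=0$, then $V$ is integral on all of $B$. If $i\ge1$, then~\eqref{eq:round} shows that the image under $\pi$ of the set in Lemma~\ref{lem:leaf} contains an integer point, since $B$ is $0$-thick. In both cases the final cell contains a point $x$ with $Vx\in\Z^\ell$. So this cell is not $\ell$-free, which proves the statement on partitions.

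Now take a branch-and-cut proof of rank $\ell$. Replace each inner node by a chain of binary splits: split by $H_1$, split the complement by $H_2$, and so on. Attach the $i$th subtree to the side $H_i$, and make the last complement a leaf. This is a binary space partition with one leaf for each node of the proof. Every cell is empty or is contained in one of the sets $D\setminus(H_1\cup\dots\cup H_s)$, so every cell is $\ell$-free.
\end{proof}

\section{Proofs of Theorems~\ref{thm:knapsack} and~\ref{thm:random} and Corollary~\ref{cor:variance}}\label{sec:instances}

We use two known results. The first is the slicing theorem of Klartag and Lehec. The second is a mean value formula for random lattices; see Thunder~\cite{Thunder} and Shapira and Weiss~\cite{SW}. Let $\kappa_j$ be the volume of the Euclidean unit ball in $\R^j$.

\begin{theorem}[\cite{KL}]\label{thm:slicing}
There is a constant $C_1$ such that every log-concave probability density on $\R^k$ with covariance matrix $\Sigma$ is bounded by $C_1^k(\det\Sigma)^{-1/2}$.
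\end{theorem}

\begin{theorem}[\cite{Thunder}]\label{thm:thunder}
Let $1\le k<n$. In a Haar-random lattice of determinant one in $\R^n$, the expected number of primitive sublattices of rank $k$ and determinant at most $\Delta$ is $c_{n,k}\Delta^n$, where
\[
c_{n,k}=\frac1n\binom nk\prod_{i=1}^k\frac{\kappa_{n-k+i}}{\kappa_i}\cdot\frac{\prod_{i=2}^k\zeta(i)}{\prod_{i=n-k+1}^n\zeta(i)} .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
The body $K$ has volume $2^{-n}$. Averaging over $w$, it contains an integer point with probability at most $2^{-n}$.

For $1\le j\le n$ we have $n^{-j/2}\le\kappa_j\le2^{O(n)}n^{-j/2}$. Hence $c_{n,k}\le C_2^{nk}n^{-k(n-k)/2}$ for a constant $C_2$. Put
\[
\Delta_k=\Big(\frac{n^{(n-k)/(2n)}}{2C_2}\Big)^k,
\]
so that $c_{n,k}\Delta_k^n\le2^{-nk}$. The dual lattice $\Lambda^*$ of $T\Z^n$ is also Haar-random. By Theorem~\ref{thm:thunder}, with probability at least $1-2\cdot2^{-n}$, all its primitive sublattices of each rank $k<n$ have determinant greater than $\Delta_k$. Assume that this holds.

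The covariance matrix of $K_0$ is $L^2I$, where $L$ is bounded below by an absolute constant. Let $X$ be uniform in $K$ and let $V\in\Z^{k\times n}$ satisfy $V\Z^n=\Z^k$. The rows of $VT^{-1}$ form a basis of a primitive sublattice of $\Lambda^*$. So the covariance matrix $\Sigma$ of $VX$ has $(\det\Sigma)^{1/2}\ge(L/2)^k\Delta_k$. Take $m=\lfloor(1-\eps/2)n\rfloor$. By Theorem~\ref{thm:slicing}, there is an absolute constant $c>0$ such that
\begin{equation}\label{eq:instance}
K\text{ is $cn^{\eps/4}$-spread up to rank }m .
\end{equation}
For $\ell\le(1-\eps)n$ and large $n$, Theorem~\ref{thm:main} gives the lower bound
\[
\big(cn^{\eps/4}\big)^{(\eps n/2-1)/56}\ \ge\ n^{\eps^2n/450}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knapsack}]
Let $K_0$ be a regular simplex, and fix an outcome of the preceding proof in which $K$ has no integer point and the determinant bounds hold. A convex subset of $K$ with at least a quarter of its volume satisfies~\eqref{eq:instance} with $c/4$ in place of $c$, and so obeys the same lower bound. We find such a subset that is equivalent to a knapsack polytope. We may apply unimodular maps and integer translations freely.

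\medskip\noindent\emph{A rational simplex.}
Choose $T$ so that the rows of $T^{-1}$ form an LLL-reduced basis of $\Lambda^*$~\cite{LLL}. The product of their lengths is at most $2^{n^2}$, and each length is at least $\Delta_1\ge1$. So $T$ and $T^{-1}$ have norm $2^{O(n^2)}$. After an integer translation, $K$ lies in the ball of radius $2^{O(n^2)}$ about the origin, and it contains a ball of radius $2^{-O(n^2)}$. Moving its vertices slightly inward to rational points gives a simplex
\[
K_1=\{x:Gx+h\ge0\}\subseteq K,\qquad\vol K_1\ge\tfrac12\vol K,
\]
where $G\in\Z^{(n+1)\times n}$ and $h\in\Z^{n+1}$ have polynomial size. Passing to Hermite normal form by a unimodular change of variables, we may assume that $G_{ij}=0$ for $j>i$.

\medskip\noindent\emph{Removing congruences.}
Let $q=4^s$, where $s$ is a sufficiently large polynomial in $n$. Put
\[
G'=qG+F,\qquad h'=qh-\sqrt q\,\mathbf 1,
\]
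where $F_{i,i+1}=1$ for $1\le i<n$, the entry $F_{n+1,1}=e$ is an integer chosen below, and the other entries of $F$ are zero.

The first $n-1$ rows of $G'$ map $\Z^n$ onto $\Z^{n-1}$. Their kernel is spanned by an integer vector $g$ with $g_1=1$. The last two rows take values $\alpha$ and $\beta+e$ at $g$, where the integers $\alpha,\beta$ do not depend on $e$. Up to sign, $\alpha$ is the determinant of the first $n$ rows of $G'$. It is nonzero for our choice of $s$, because the first $n$ rows of $G$ are independent, and $\log|\alpha|\le n^{O(1)}s$. By Iwaniec's bound on the Jacobsthal function~\cite{Iwaniec}, every interval of $O(\log^2(2|\alpha|))$ consecutive integers contains one that is coprime to $\alpha$. So we can choose $0\le e\le n^{O(1)}s^2$ with $\gcd(\alpha,\beta+e)=1$.

We claim that $G'x\in\Z^{n+1}$ implies $x\in\Z^n$. After subtracting an integer vector from $x$, we may assume that $x=\tau g$. Then $\tau\alpha$ and $\tau(\beta+e)$ are integers, so $\tau$ is an integer.

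\medskip\noindent\emph{The knapsack.}
Let $K_2=\{x:G'x+h'\ge0\}$. For our choice of $s$, we have $\|Fx\|_\infty\le\sqrt q$ on a ball that contains $K_1$ in its interior. Within this ball, and then everywhere by convexity,
\[
\{x:Gx+h\ge2q^{-1/2}\mathbf 1\}\subseteq K_2\subseteq K_1 .
\]
Thus $K_2$ has no integer point and $\vol K_2\ge\frac14\vol K$.

Let $a$ be a primitive integer vector with $a^\top G'=0$, and let $b=\langle a,h'\rangle$. Both have polynomial size. The map $x\mapsto G'x+h'$ takes $K_2$ onto $\{y\ge0:\langle a,y\rangle=b\}$. This set is bounded and $n$-dimensional, so after a change of sign $a$ and $b$ are positive. By the claim, it has no integer point. Finally, the map has integer coefficients, so preimages of $\ell$-free sets are $\ell$-free. A proof for the knapsack polytope therefore pulls back to a proof for $K_2$ of the same rank and size.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:variance}]
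Let $V\in\Z^{k\times n}$ satisfy $V\Z^n=\Z^k$, and let $\Sigma$ be the covariance matrix of $VX$. We have $p^\top\Sigma p\ge\sigma^2$ for all nonzero $p\in\Z^k$, so Minkowski's theorem gives $(\det\Sigma)^{1/2}\ge(\sigma/\sqrt k)^k$. By Theorem~\ref{thm:slicing}, the body $K$ is $\sigma/(C_1\sqrt m)$-spread up to rank $m$, for every $m$. Take $\lambda=C_0\log^{21}(2n)$ and $m=\min\{n-1,\lfloor\sigma^2/(C_1\lambda)^2\rfloor\}$. If $m\ge2$, apply Theorem~\ref{thm:main} with $\ell=1$. Otherwise the asserted exponent is bounded, and the claim holds because every proof has at least two nodes.
\end{proof}

\end{document}
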